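# Large-data global well-posedness for one-dimensional quasilinear Schrödinger equations, and the stability dichotomy for black solitons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a regular solution of the one-dimensional quasilinear Schrödinger equation can break down only if its amplitude becomes unbounded or its dispersion degenerates. This gives global well-posedness for data of arbitrary size for the standard models, on zero or nonzero background. For the Euler–Korteweg system with arbitrary capillarity, it shows that breakdown requires vacuum or unbounded density. We then prove both halves of the Vakhitov–Kolokolov criterion for black solitons: a negative slope gives global existence and Lipschitz orbital stability, and a positive slope gives nonlinear instability.

## 1. Introduction and results

We study
$$i\Psi_t+\Psi_{xx}+f(|\Psi|^2)\Psi+\kappa\,\Psi\,h'(|\Psi|^2)\,\partial_x^2h(|\Psi|^2)=0,\qquad x\in\mathbb R. \tag{QLS}$$
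Here $f,h$ are smooth real functions on $[0,\infty)$ and $\kappa\in\mathbb R$. At infinity $|\Psi|\to r_0\ge0$, where $r_0f(r_0^2)=0$. Put
$$\rho=|\Psi|^2,\qquad k(\rho)=\kappa h'(\rho)^2,\qquad \nu(\rho)=1+2\rho k(\rho),\qquad F(\rho)=\int_\rho^{r_0^2}f .$$
The dispersion is nondegenerate where $\nu>0$. The energy is
$$E(\Psi)=\int |\Psi_x|^2+\tfrac12k(\rho)\rho_x^2+F(\rho).$$

### Previous results

*The Cauchy problem.* Local well-posedness is due, in various settings, to Poppenberg, Colin, Kenig–Ponce–Vega [KPV] and Marzuola–Metcalfe–Tataru [MMT]. Benzoni-Gavage, Danchin and Descombes [BDD] treated the Euler–Korteweg system. Le Quiniou [LQ] announces local well-posedness of (QLS) in $H^s$ for $s>5/2$. Ifrim and Tataru [IT] reach $s>1$ for small data and cubic nonlinearities on zero background. All these results need more regularity than the energy controls.

The known global results concern small data: see de Bouard–Hayashi–Saut [BHS], Ifrim–Tataru [IT], and Audiard–Haspot [AH] in dimension at least three. For large data, I know of global regularity only for equations that reduce to semilinear or integrable ones, such as Schrödinger maps [CSU]. Accordingly, the stability theorems of [BDDJ, CJS, LQ] hold only up to a possibly finite time of existence.

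*Black solitons.* For $\kappa=0$, Chiron [C] proved that the sign of the momentum slope $P'(0)$ decides stability, building on the linear analysis of Di Menza and Gallo. For $\kappa\ne0$, [LQ] proves that $P'(0)<0$ implies stability during the lifespan, with Hölder exponent $1/8$. For instability it reports only numerical evidence.

### New results

Fix a real number $s\ge3$. Call $\Psi_0$ *admissible* if
$$|\Psi_0|-r_0\in L^2,\qquad \partial_x\Psi_0\in H^{s-1},\qquad \inf\nu(|\Psi_0|^2)>0 .$$

**Theorem 1.** *Every admissible datum generates a unique maximal solution $\Psi\in\Psi_0+C([0,T^*);H^s)$ with admissible values. It conserves $E$, and on compact time intervals it depends continuously on $H^s$ perturbations of $\Psi_0$. If $T^*<\infty$, then*
$$\sup_{[0,T^*)\times\mathbb R}|\Psi|=\infty\qquad\text{or}\qquad\inf_{[0,T^*)\times\mathbb R}\nu(|\Psi|^2)=0 .$$

No smallness is assumed, and there is no sign condition on $f$ or $\kappa$.

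**Corollary 2.** *In each of the following cases the solution exists for all $t\in\mathbb R$, and $\|\Psi_{xx}(t)\|_2\le Ce^{C|t|}$.*

*(a) For some $R\in(r_0,\infty]$, we have $\nu>0$ and $F\ge0$ on $[0,R^2)$, $\sup|\Psi_0|<R$, and*
$$E(\Psi_0)<4\int_{r_0}^R\sqrt{\nu(r^2)F(r^2)}\,dr .$$

*(b) $r_0=0$, $\nu(\rho)\ge c(1+\rho)^\alpha$ and $f(\rho)\le C(1+\rho)^\beta$, with $c>0$ and $0\le\beta<\alpha+2$.*

Case (a) covers **all** admissible data if $\kappa\ge0$ and $f$ is strictly decreasing with $f(r_0^2)=0$. This includes the three physical models of [LQ] for every $\kappa\geq0$. Case (b) covers all data for the superfluid film equation ($h=\rho$, $\kappa>0$) with focusing cubic or quintic nonlinearity. It also covers the relativistic laser model, where $\nu=(1+\rho)^{-1}$ and $f$ is bounded.

**Corollary 3.** *Let $K>0$ and $\Pi$ be smooth on $(0,\infty)$, and let $\bar\rho>0$. A solution $(\rho-\bar\rho,u)\in C_t(H^s\times H^{s-1})$ of the Euler–Korteweg system*
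$$\rho_t+(\rho u)_x=0,\qquad u_t+uu_x+\Pi(\rho)_x=\big(K(\rho)\rho_{xx}+\tfrac12K'(\rho)\rho_x^2\big)_x$$
*continues as long as $\rho$ stays in a compact subset of $(0,\infty)$. If $\Pi'(\bar\rho)>0$, data in this class that are small in $H^1\times L^2$ give global solutions.*

For black solitons we make the assumptions of [LQ]:
$$r_0>0,\qquad \nu>0\text{ on }[0,r_0^2],\qquad F>0\text{ on }[0,r_0^2),\qquad F''(r_0^2)>0. \tag{H}$$
The black soliton is the odd solution $U$ of $U'=\sqrt{F(U^2)/\nu(U^2)}$ with $U(\pm\infty)=\pm r_0$. Define
$$\Lambda=\lim_{\delta\downarrow0}\Big(\int_\delta^\infty\frac{(r_0^2-U^2)^2}{U^2}\,dx-\frac{r_0^4}{F(0)\,\delta}\Big).$$
The substitution $r=U(x)$ gives
$$\Lambda=-\frac{8r_0^3}{3\sqrt{F(0)}}+\int_0^{r_0}\frac{(r^2-r_0^2)^2}{r^2}\Big(\sqrt{\frac{\nu(r^2)}{F(r^2)}}-\frac1{\sqrt{F(0)}}\Big)dr .$$
This is the slope $P_\kappa'(0)$ computed in [LQ], where the upper limit is misprinted as $r_0^2$. Set
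$$d(\psi)^2=\|\psi_x-U_x\|_2^2+\||\psi|^2-U^2\|_2^2+|\psi(0)|^2,\qquad \operatorname{dist}(\psi)=\inf_{x_0,\varphi}d\big(e^{-i\varphi}\psi(\cdot+x_0)\big).$$
Near $U$, the quantity $d(\psi)$ is equivalent to the energy distance from $\psi$ to $U$ used in [LQ].

**Theorem 4.** *Assume (H).*

*(i) If $\Lambda<0$, every admissible datum with $\operatorname{dist}(\Psi_0)$ small enough gives a global solution. There are $C^1$ functions $x_0,\varphi$ such that*
$$d\big(e^{-i\varphi(t)}\Psi(t,\cdot+x_0(t))\big)+|\dot x_0(t)|+|\dot\varphi(t)|\le C\operatorname{dist}(\Psi_0)\qquad\text{for all }t\in\mathbb R .$$

*(ii) If $\Lambda>0$, there are $\delta_0>0$ and a real Schwartz function $Y$ with the following property. For all small $\delta>0$, the solution with datum $U+i\delta Y$ satisfies $\operatorname{dist}(\Psi(t))\ge\delta_0$ at some time $t<T^*$.*

For $f=1-\rho$ and $h=\rho$, the number $\kappa_0\approx3.636$ of [LQ] is therefore the exact stability threshold. We do not treat the borderline case $\Lambda=0$, asymptotic stability, or well-posedness for data that merely have finite energy.

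### Method

We write (QLS) as a Schrödinger map equation with a variable dispersion coefficient. Let $N$ be the size of the second derivative of the solution. Let $Q$ be the $L^2$ norm of the derivative of its kinetic energy density. We construct functionals $I=O(N)$ and $\mathcal H\simeq N^2$ such that
$$\dot I\ge cQ^2-CN^{3/2},\qquad |\dot{\mathcal H}|\le C\big(N^2+NQ^{4/3}\big).$$
Then $\mathcal H^{3/4}-I$ satisfies a *linear* Gronwall inequality, for data of any size.

The functional $I$ is a corrected form of the one-dimensional interaction Morawetz functional of Planchon–Vega and Colliander–Grillakis–Tzirakis. The use of corrected densities in such functionals appears, for small data, in [IT]. The weights of Section 4 are as in [BDD], and the variable $\eta$ of Section 6 comes from Gravejat–Smets [GS]. The proofs themselves use only textbook results.

## 2. Geometric formulation

Let $\Omega\subset\mathbb R^2$ be open, with a smooth Riemannian metric $g$. Let $D$ be its Levi-Civita derivative and $J$ its rotation by $\pi/2$. Let $a>0$ be a smooth function and $X$ a smooth vector field on $\Omega$. Consider
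$$\psi_t=a(\psi)\,J D_x\psi_x+X(\psi). \tag{G}$$
For (G), *admissible* means that $\psi_0(\mathbb R)$ is relatively compact in $\Omega$, $\partial_x\psi_0\in H^{s-1}$, and $X(\psi_0)\in L^2$.

**Theorem 5.** *Every admissible datum generates a unique maximal solution $\psi\in\psi_0+C([0,T^*);H^s)$ of (G) with admissible values, depending continuously on the datum. Suppose that on $[0,T)$, with $T\le T^*$, it takes values in a compact set $\mathcal K\subset\Omega$ and satisfies $\|\psi_x\|_2\le M$. Then*
$$\|\psi_{xx}(t)\|_2\le Ce^{Ct}\big(1+\|\psi_{xx}(0)\|_2\big)\quad\text{on }[0,T),\qquad C=C(\mathcal K,M).$$
*If moreover $T<\infty$, then $T<T^*$.*

### Calculus along a map

In Sections 2–4 we identify tangent vectors with complex numbers through an oriented $g$-orthonormal frame on $\Omega$, so that $J=i$. Let $\omega$ be the connection form of this frame.

Vectors have *charge* $1$ and scalar functions have charge $0$. Charges add under multiplication and change sign under conjugation. On quantities of charge $n$,
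$$D_x=\partial_x+in\,\omega(\psi_x),\qquad D_t=\partial_t+in\,\omega(\psi_t).$$
These operators obey the Leibniz rule and are ordinary derivatives on charge $0$. All integrands below have charge $0$, so we can integrate by parts as usual. **A prime denotes $D_x$, and $z=\psi_x$.**

A *coefficient* is a smooth function on $\Omega$, of some charge, evaluated at $\psi$. For every coefficient $c$ there are coefficients $c_1,c_2$ with
$$c'=c_1z+c_2\bar z,\qquad D_tc=c_1\psi_t+c_2\bar\psi_t. \tag{2.1}$$
For a real scalar function $\phi$ on $\Omega$, put $\gamma_\phi=\overline{\operatorname{grad}\phi}$. Then
$$\phi'=\operatorname{Re}(\gamma_\phi z),\qquad \gamma_\phi'=H_\phi z+\lambda_\phi\bar z,\qquad\text{with }\lambda_\phi\text{ real}. \tag{2.2}$$
Indeed, the Hessian $(\xi,\zeta)\mapsto\operatorname{Re}\big((H_\phi\xi+\lambda_\phi\bar\xi)\zeta\big)$ is symmetric.

The connection is torsion-free and $d\omega$ is a multiple of the area form. Hence, for vector fields $\xi$ along $\psi$,
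$$D_tz=(\psi_t)',\qquad D_t(\xi')=(D_t\xi)'+i\Theta\xi,\qquad \Theta=c_0\operatorname{Im}(\bar z\psi_t), \tag{2.3}$$
where $c_0$ is a real coefficient.

Write $\|z\|_{H^n}^2=\sum_{j\le n}\|z^{(j)}\|_2^2$. At a fixed time, a unimodular change of frame turns $D_x$ into $\partial_x$. The usual Gagliardo–Nirenberg and Moser inequalities therefore apply.

A *monomial of type $(p,\sigma)$* is a coefficient times $p$ factors $z^{(j_l)}$ or $\bar z^{(j_l)}$, with $\sum j_l=\sigma$. Suppose that $\|z\|_2\lesssim1$, $p\ge2$, all $j_l\le n$, and at most two of the $j_l$ equal $n$. Placing the two highest factors in $L^2$ and the others in $L^\infty$ gives
$$\int\prod_l|z^{(j_l)}|\lesssim(1+\|z\|_{H^n})^{(\sigma+p/2-1)/n}. \tag{2.4}$$

The difference $z^{(n)}-\partial_x^n\psi_x$ is a sum of monomials with $p\ge2$ and $\sigma+p=n+1$, written with either kind of derivative. So if $\psi$ takes values in $\mathcal K$ and $\|\psi_x\|_2\le M$, then (2.4) gives
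$$1+\|z\|_{H^n}\simeq1+\|\psi_x\|_{H^n}. \tag{2.5}$$

## 3. The a priori estimate

In this section $\psi$ is a smooth solution of (G), meaning that $\psi_x\in C^1_tH^n$ for all $n$. It takes values in $\mathcal K$ and satisfies $\|\psi_x\|_2\le M$. Constants depend only on $\mathcal K$ and $M$. Put
$$e=|z|^2,\qquad m=\operatorname{Im}(\bar zz'),\qquad N=1+\|z'\|_2,\qquad Q=1+\|e'\|_2 .$$
Then
$$\bar zz'=\tfrac12e'+im,\qquad e|z'|^2-m^2=\tfrac14(e')^2. \tag{3.1}$$

Since $\psi_t=iaz'+X$, (2.3) gives
$$D_tz=i(az')'+X',\qquad D_tz'=i(az')''+X''+i\Theta z. \tag{3.2}$$
Here $X'=O(|z|)$ and $X''=O(|z'|+|z|^2)$. Also
$$\Theta=\tfrac12c_0ae'+O(|z|),$$
and $D_tc=O(1+|z'|)$ for every coefficient $c$. We will also use
$$e_t+2(am)'=2\operatorname{Re}(\bar zX'),\qquad \phi_t=-a\operatorname{Im}(\gamma_\phi z')+\operatorname{Re}(\gamma_\phi X). \tag{3.3}$$

We have $\|z\|_\infty\lesssim N^{1/2}$. Since $\|e\|_\infty^{3/2}\le\frac32\int|z||e'|$, we also have $\|z\|_\infty\lesssim Q^{1/3}$. Thus, for $j\ge1$,
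$$\int|z|^{j+1}\lesssim Q^{\frac{j-1}3},\qquad \int|z|^j|z'|\lesssim NQ^{\frac{j-1}3},\qquad \int|z||z'||e'|\lesssim NQ^{4/3}. \tag{3.4}$$

**Lemma 6.** *The integral of a charge-zero monomial of type $(5,1)$ is $O(Q^{5/3})$.*

*Proof.* Up to conjugation, the monomial is $c\,z^j\bar z^lz'$ with $j+l=4$. Using $z\bar z'=e'-\bar zz'$, we find
$$(z^{j+1}\bar z^l)'=(j+1-l)\,z^j\bar z^lz'+l\,z^j\bar z^{l-1}e' .$$
The integer $j+1-l$ is odd, hence nonzero. After an integration by parts, the integral is therefore bounded by $C\int(|z|^3|e'|+|z|^6)\lesssim Q^{5/3}$. ∎

### 3.1. An interaction inequality

**Proposition 7.** *There is a functional $I$ with $|I|\lesssim N$ and $\dot I\ge c_*Q^2-CN^{3/2}$, where $c_*>0$.*

*Proof.* Let $\mathcal E$ denote any expression that is $O(|z||z'|+|z|^3+|z|^3|z'|)$. By (3.4), $\int|\mathcal E|\lesssim NQ^{2/3}$. From (3.2),
$$m_t=\operatorname{Re}\big(\bar z(az')''-\bar z'(az')'\big)+\mathcal E=\tfrac12(ae')''-2a(|z'|^2)'-3a'|z'|^2+\mathcal E .$$
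Let $b=\sqrt a$. Multiplying by $b$ gives
$$(bm)_t=\Big(\tfrac12b(ae')'-\tfrac12ab'e'-2b^3|z'|^2\Big)'+\tfrac12ab''e'+b_tm+\mathcal E .$$
We have $b''=\operatorname{Re}(\gamma_bz')+O(|z|^2)$. By (3.1) and (3.3),
$$\tfrac12ab''e'+b_tm=a\operatorname{Re}\big(\gamma_b\bar z(z')^2\big)+\mathcal E .$$

This cubic source can be removed. Since $e'z'-z|z'|^2=\bar z(z')^2$,
$$\begin{aligned}\partial_t(\gamma_bz^2\bar z)&=i\gamma_b\big(2e(az')'-z^2(a\bar z')'\big)+\mathcal E\\&=\big(ia\gamma_b(2ez'-z^2\bar z')\big)'-2ia\gamma_b\bar z(z')^2+\mathcal E .\end{aligned}$$
Therefore the density
$$\mu=bm+\tfrac12\operatorname{Im}(\gamma_bz^2\bar z)$$
satisfies
$$\mu_t+S'=\mathcal E,\qquad S=2b^3|z'|^2-\tfrac12b(ae')'+S_3,$$
where $S_3$ is a sum of monomials of type $(3,1)$.

Let $G(x)=\int_{-\infty}^xe$ and $I=\int G\mu$. We have $0\le G\lesssim1$ and $\int|\mu|\lesssim N$, so $|I|\lesssim N$. By (3.3), $G_t=-2am+O(1)$. Hence
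$$\dot I=\int(eS-2am\mu)+O(NQ^{2/3}).$$
Integrate the term $-\frac12eb(ae')'$ by parts. Up to monomials of type $(5,1)$, the integrand becomes
$$2b^3\big(e|z'|^2-m^2\big)+\tfrac12b^3(e')^2=b^3(e')^2 .$$
Lemma 6 now gives
$$\dot I=\int a^{3/2}(e')^2+O\big(Q^{5/3}+NQ^{2/3}\big).$$
We conclude by Young's inequality, using $NQ^{2/3}\le\theta Q^2+C_\theta N^{3/2}$ with $\theta$ small. ∎

### 3.2. A modified energy

**Proposition 8.** *There is a coefficient $c$ such that, for every large constant $C_0$, the functional*
$$\mathcal H=C_0+\int\Big(a|z'|^2+a'e'-\operatorname{Re}(c\,z^3\bar z)\Big)$$
*satisfies $\mathcal H\simeq N^2$ and $|\dot{\mathcal H}|\lesssim N^2+NQ^{4/3}$.*

*Proof.* The last two terms integrate to $O(N^{3/2})$, which gives $\mathcal H\simeq N^2$.

Write $\approx$ for equality up to $O(N^2+NQ^{4/3})$. By (3.4), we may discard any integrand bounded by a multiple of
$$|z'|^2,\qquad |z||z'||e'|,\qquad |z|^j|z'|\quad\text{or}\quad|z|^{j+1}\qquad(1\le j\le4).$$
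In particular we may discard bounded multiples of $e'm$. Let $\gamma,H,\lambda$ be the coefficients in (2.2) for $\phi=a$.

*First term.* Since $\operatorname{Re}\int i\,a\bar z'(az')''=0$, (3.2) and (3.3) give
$$\frac d{dt}\int a|z'|^2\approx-\int a\operatorname{Im}(\gamma z')|z'|^2. \tag{3.5}$$

*Second term.* By (3.3) and two integrations by parts,
$$\frac d{dt}\int a'e'\approx\int(a_t)'e'-2\int a\,a'''m .$$
Moreover,
$$\begin{aligned}(a_t)'&=-a\operatorname{Im}(\gamma z'')+O(|z||z'|+|z|),\\ a''&=\operatorname{Re}(\gamma z'+Hz^2)+\lambda e,\\ a'''&=\operatorname{Re}(\gamma z''+3Hzz')+\tfrac32\lambda e'+O(|z|^3).\end{aligned}$$
The last line uses that $\lambda$ is real. By (3.1),
$$\operatorname{Im}(\gamma z'')e'+2\operatorname{Re}(\gamma z'')m=\operatorname{Im}\big(\gamma\bar z\,((z')^2)'\big),$$
$$\operatorname{Re}(Hzz')\,m=\operatorname{Im}\big(He(z')^2\big)+O(|z||z'||e'|).$$
Consequently
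$$\frac d{dt}\int a'e'\approx\operatorname{Im}\int(a\gamma\bar z)'(z')^2-6\operatorname{Im}\int aHe(z')^2 .$$

Now $a\gamma=\gamma_{a^2/2}$, so $(a\gamma)'=\tilde Hz+\tilde\lambda\bar z$ with $\tilde\lambda$ real. The contribution of $\tilde\lambda$ is $\tilde\lambda\operatorname{Im}\big((\bar zz')^2\big)=\tilde\lambda e'm$, which we discard. Thus
$$\frac d{dt}\int a'e'\approx\int a\operatorname{Im}(\gamma z')|z'|^2+\operatorname{Im}\int(\tilde H-6aH)\,e(z')^2. \tag{3.6}$$

*Third term.* For any coefficient $c$ of charge $-2$,
$$\begin{aligned}\frac d{dt}\int cz^3\bar z&\approx i\int c\big(3z^2\bar z(az')'-z^3(a\bar z')'\big)\\&\approx-i\int ac\big(3(z^2\bar z)'z'-(z^3)'\bar z'\big)=-6i\int ac\,e(z')^2 .\end{aligned}$$
The real part is $6\operatorname{Im}\int ac\,e(z')^2$. With $c=(\tilde H-6aH)/(6a)$, this equals the sum of the right-hand sides of (3.5) and (3.6). Hence $\dot{\mathcal H}\approx0$. ∎

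The symmetry of the Hessian is essential here. Imaginary parts of $\lambda$ or $\tilde\lambda$ would produce terms in $m^2$, which we could not discard.

### 3.3. The bound on two derivatives

By Proposition 8 and Young's inequality,
$$\frac d{dt}\mathcal H^{3/4}\le C\big(N^{3/2}+N^{1/2}Q^{4/3}\big)\le c_*Q^2+C'N^{3/2}.$$
Since $|I|\lesssim N$, taking $C_0$ large ensures that $\Phi=\mathcal H^{3/4}-I\simeq N^{3/2}$. Proposition 7 then gives $\dot\Phi\le C\Phi$. Therefore
$$N(t)\le Ce^{Ct}N(0). \tag{3.7}$$

### 3.4. The bound on three derivatives

**Proposition 9.** *If also $N\le B$ on $[0,T]$, then $Z=1+\|z''\|_2$ satisfies $Z(t)\le C_Be^{C_Bt}Z(0)$ on $[0,T]$.*

*Proof.* Every charge-zero monomial with $p\ge2$ and $\sigma\le4$ has integral $O(Z^2)$. To see this, integrate by parts until every factor has order at most two. Then use $\|z\|_\infty+\|z\|_{H^1}\lesssim1$ and $\|z'\|_\infty\lesssim Z^{1/2}$. We compute modulo such integrals.

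Up to monomials with $p\geq1$ and $\sigma\le2$,
$$D_tz''=ia^{-2}(a^3z''')'+3ia''z''+ia'''z' .$$
The first two terms contribute nothing to $\frac d{dt}\int a^2|z''|^2$. Hence
$$\begin{aligned}\frac d{dt}\int a^2|z''|^2&=-2\int a^2\Big(\operatorname{Im}(\gamma z')|z''|^2+\operatorname{Re}(\gamma z'')\operatorname{Im}(z'\bar z'')\Big)+O(Z^2)\\&=\operatorname{Im}\int a^2\gamma\big((z'')^2\bar z'-3z'|z''|^2\big)+O(Z^2).\end{aligned}$$

Let $u_l=z^{(j_l)}$ with $j_1+j_2+j_3=3$. When we differentiate $\int a\gamma u_1u_2\bar u_3$, we may replace $D_tu_l$ by $iau_l''$ and treat all coefficients as constants, because every other term has $\sigma\le4$. Two integrations by parts give
$$\frac d{dt}\operatorname{Re}\int a\gamma\,u_1u_2\bar u_3=2\operatorname{Im}\int a^2\gamma\,u_1'u_2'\bar u_3+O(Z^2).$$
It follows that
$$C_1+\int a^2|z''|^2+\operatorname{Re}\int a\gamma\Big(\tfrac32zz'\bar z''-\tfrac12(z')^2\bar z'\Big)$$
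has derivative $O(Z^2)$. The correction is $O(Z)$, so this functional is comparable to $Z^2$ for large $C_1$. Gronwall's inequality concludes. ∎

## 4. Local theory and proof of Theorem 5

Given an admissible $\psi_0$, let $v$ be a mollification of it at a small scale. Then $v$ is admissible, $v_x$ and $X(v)$ lie in $H^\infty$, and $u_0=\psi_0-v\in H^s$. We write $u=\psi-v$.

**Step 1: smooth data.** For $u_0\in H^\infty$ and $0<\delta\le1$, consider
$$\psi_t=-\delta z'''+iaz'+X .$$
In Euclidean coordinates this reads $u_t+\delta\partial_x^4u=\mathcal N(u)$, where $\mathcal N$ is locally Lipschitz from $H^n$ to $H^{n-3}$ for $n\ge4$. For $t\le1$, the operator $e^{-\delta t\partial_x^4}$ maps $H^{n-3}$ to $H^n$ with norm $O_\delta(t^{-3/4})$. The contraction principle gives a smooth solution. It persists while $\|u\|_{H^4}$ is bounded and the range of $\psi$ stays in a compact subset of $\Omega$.

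Let $E_n=\sum_{j\le n}\int a^j|z^{(j)}|^2$ with $n\ge2$. While the range lies in a compact set $\mathcal K'$ and $\|z\|_{H^2}\le B$, we claim that
$$\dot E_n+c_n\delta\|z^{(n+2)}\|_2^2\le C_n(1+E_n), \tag{4.1}$$
with positive constants depending only on $n,\mathcal K',B$.

By (2.3), the part of $D_tz^{(j)}$ that does not contain $\delta$ is
$$ia^{-j}\big(a^{j+1}z^{(j+1)}\big)'+P_j .$$
Here $P_j$ is a sum of monomials with $p\ge1$, $\sigma+p\le j+3$, and all orders at most $j$. The first term contributes nothing to $\dot E_n$. Each monomial of $P_j$ either has $\sigma\le j$, or has exactly two factors, both of order at least one, with $\sigma=j+1$. Moser's inequality, applied to $z$ or to $z'$ respectively, gives $\|P_j\|_2\lesssim\|z\|_{H^j}$. The part of $a_t$ without $\delta$ is bounded.

After two integrations by parts, the terms of $\dot E_n$ that contain $\delta$ are $-2\delta\sum_j\int a^j|z^{(j+2)}|^2$ plus $\delta$ times integrals of monomials. These monomials have $p\ge3$, $\sigma+p\le2n+6$, and all orders at most $n+2$. By (2.4), their integrals are bounded by a power less than two of $1+\|z\|_{H^{n+2}}$, so they can be absorbed. This proves (4.1).

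The case $n=2$ of (4.1), including its dissipation term, also gives $\|\psi(t)-\psi_0\|_\infty\lesssim t^{1/2}$ for $t\le1$. In addition,
$$\|u_t\|_2\lesssim1+\|u\|_2+\delta\|z'''\|_2 .$$
A continuity argument now yields a time $\tau>0$ such that
$$\sup_{[0,\tau]}\|u\|_{H^n}\le C_n(1+\|u_0\|_{H^n}),\qquad n\ge3. \tag{4.2}$$
The time $\tau$ depends only on a compact set containing the range of $\psi_0$ and on a bound for $\|\partial_x\psi_0\|_{H^2}$. The constants $C_n$ depend on the same quantities and on $n,v$. Neither depends on $\delta$. Letting $\delta\to0$, the Arzelà–Ascoli theorem gives a smooth solution of (G) satisfying (4.2).

**Step 2: differences.** Let $\psi,\tilde\psi\in v+C([0,\tau];H^3)$ be two solutions. Regard $\xi=\tilde\psi-\psi$ as a vector field along $\psi$. Let $\Gamma$ denote the Christoffel symbols. The first two space derivatives of both solutions are bounded, so subtraction gives
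$$\xi_t=aJ\big(\xi_{xx}+2\Gamma(\psi_x,\xi_x)+\Gamma(\xi_x,\xi_x)\big)+O(|\xi|),$$
with coefficients evaluated at $\psi$. Thus
$$D_t\xi=ia\xi''+O(|\xi|+|\xi_x|^2).$$
Integration by parts gives $\|\xi_x\|_4^2\lesssim\|\xi\|_2\|\xi_{xx}\|_\infty$. Hence $\frac d{dt}\int a^{-1}|\xi|^2\lesssim\|\xi\|_2^2$, and
$$\sup_{[0,\tau]}\|\xi\|_2\lesssim\|\xi(0)\|_2. \tag{4.3}$$
This proves uniqueness.

**Step 3: data in $H^s$.** We use Tao's frequency envelopes. Let $\Delta_l$, $l\ge0$, be the dyadic Fourier projections. For large $j$, let $u^j$ be the solution with datum $\sum_{l\le j}\Delta_lu_0$. These solutions exist on a common interval $[0,\tau]$. Put
$$\alpha_j=2^{-j}+\sum_l2^{-|j-l|}2^{ls}\|\Delta_lu_0\|_2,$$
which is a sequence in $\ell^2$. Fix an integer $n\ge s+1$. By (4.2) and (4.3),
$$\|u^{j+1}-u^j\|_2\lesssim2^{-js}\alpha_j,\qquad\|u^{j+1}-u^j\|_{H^n}\lesssim2^{j(n-s)}\alpha_j .$$
Thus $2^{ls}\|\Delta_l(u^{j+1}-u^j)\|_2\lesssim2^{-|j-l|}\alpha_j$.

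It follows that $u^j$ converges in $C([0,\tau];H^s)$, with error $O(\|(\alpha_l)_{l\ge j}\|_{\ell^2})$. The convergence is uniform on compact sets of nearby data. Each map $u_0\mapsto u^j$ is continuous into $C([0,\tau];H^s)$, by interpolation between (4.2) and (4.3). So the limit is a solution that depends continuously on $u_0$.

Iteration gives the maximal solution, with continuous dependence on compact subintervals. Since $\tau$ does not depend on $s$, smooth data give solutions that are smooth on their whole lifespan. A solution extends past a finite time if its range stays in a compact subset of $\Omega$ and $\|\psi_x\|_{H^2}$ stays bounded.

**Step 4: continuation.** Under the hypotheses of Theorem 5, fix $T'<T$. Approximate $\psi$ in $C([0,T'];H^s)$ by smooth solutions. These take values in a fixed compact neighbourhood of $\mathcal K$ and satisfy $\|\psi_x\|_2\le M+1$.

Apply (3.7), Proposition 9 and (2.5) to them, and pass to the limit. This gives the stated bound on $\psi_{xx}$. If $T<\infty$, it also gives a bound on $\|\psi_x\|_{H^2}$ that is independent of $T'$. By Step 3, $T<T^*$. ∎

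## 5. Proofs of Theorem 1 and its corollaries

**Proof of Theorem 1.** On $\Omega=\{\psi\in\mathbb C:\nu(|\psi|^2)>0\}$, define
$$g_\psi(\xi,\xi)=|\xi|^2+2k(|\psi|^2)\big(\operatorname{Re}\bar\psi\xi\big)^2 .$$
Its matrix $\mathsf G$ has eigenvalues $1$ and $\nu$. So $g$ is a smooth metric, including at $\psi=0$, and $E=\int g(\Psi_x,\Psi_x)+F(\rho)$.

The Euclidean $L^2$ gradient of $E/2$ is $-\mathsf GD_x\Psi_x-f\Psi$. Equation (QLS) says that this gradient equals $J_0\Psi_t$, where $J_0$ is the Euclidean rotation by $\pi/2$. Thus
$$\Psi_t=J_0\mathsf G\,D_x\Psi_x+fJ_0\Psi .$$
The matrix $J_0\mathsf G$ is $g$-skew and its square is $-\nu$, so $J_0\mathsf G=\sqrt\nu\,J$. Hence (QLS) is (G) with $a=\sqrt\nu$ and $X=fJ_0\psi$.

Theorem 5 gives the maximal solution. Since $\Psi-\Psi_0\in C^1_tH^1$, differentiation shows that $E$ is conserved. If $r_0=0$, so is $\int\rho$.

Suppose that $T^*<\infty$ and that neither alternative of the theorem holds. Then $\Psi$ stays in a compact subset of $\Omega$, and
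$$\|\Psi_x\|_2^2\lesssim|E|+\int|F(\rho)| .$$
If $r_0=0$, then $|F(\rho)|\lesssim\rho$, so the right-hand side is bounded. If $r_0>0$, then $|F(\rho)|\lesssim(\rho-r_0^2)^2$. The identity $\rho_t=-2\partial_x\operatorname{Im}(\bar\Psi\Psi_x)$ gives
$$\frac d{dt}\|\rho-r_0^2\|_2^2=4\int\rho_x\operatorname{Im}(\bar\Psi\Psi_x)\lesssim\|\Psi_x\|_2^2\lesssim1+\|\rho-r_0^2\|_2^2 .$$
In both cases $\|\Psi_x\|_2$ is bounded on $[0,T^*)$. This contradicts Theorem 5. ∎

**Proof of Corollary 2.** Let $r=|\Psi|$ and $A=\int g(\Psi_x,\Psi_x)$. Then $A\ge\int\nu r_x^2$.

(a) As long as $\sup r<R$,
$$E\ge2\int\sqrt{\nu F}\,|r_x|\ge4\int_{r_0}^{\sup r}\sqrt{\nu(y^2)F(y^2)}\,dy .$$
By continuity, $\sup r$ stays below a fixed number $R_1<R$. Also $A\le E$.

(b) Let $L=1+\|\rho\|_\infty$. Conservation of $\int\rho$ and of $E$ gives
$$L^{(\alpha+2)/2}-1\lesssim\int r(1+r^2)^{\alpha/2}|r_x|\lesssim A^{1/2},\qquad A=E-\int F\lesssim L^\beta .$$
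Since $\beta<\alpha+2$, both $L$ and $A$ are bounded.

In both cases Theorem 5 applies with $\mathcal K$ and $M$ independent of time. Negative times follow from the symmetry $\Psi\mapsto\bar\Psi(-t)$. ∎

**Proof of Corollary 3.** Put $\Psi=\sqrt\rho\,e^{i\theta}$, where
$$2\theta_x=u,\qquad 2\theta_t=-\tfrac12u^2+\Pi(\bar\rho)-\Pi(\rho)+K\rho_{xx}+\tfrac12K'\rho_x^2 .$$
The system is then equivalent to
$$i\Psi_t+\Psi_{xx}+\big(f+k\rho_{xx}+\tfrac12k'\rho_x^2\big)\Psi=0,\qquad 2f=\Pi(\bar\rho)-\Pi,\quad 2k=K-1/\rho .$$
Here $\nu=\rho K>0$. The proof of Theorem 1 applies verbatim on $\Omega=\mathbb C\setminus\{0\}$, with $r_0^2=\bar\rho$.

If $\Pi'(\bar\rho)>0$, then $F>0$ in a punctured neighbourhood of $\bar\rho$. For small data, the argument of Corollary 2(a), used on both sides of $\bar\rho$, keeps $\rho$ close to $\bar\rho$. ∎

## 6. Black solitons: proof of Theorem 4

From now on $i$ is the usual imaginary unit and primes are ordinary derivatives.

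### 6.1. Expansions and modulation

Let $\mathcal G(\rho)=\int\frac12k(\rho)\rho_x^2+F(\rho)$. Then (QLS) reads
$$i\Psi_t=-\Psi''+\nabla\mathcal G(|\Psi|^2)\Psi .$$
Put $w=\nabla\mathcal G(U^2)$. The Hessian of $\mathcal G$ at $U^2$ has the form $\mathcal B=-\partial_xk(U^2)\partial_x+W$. By (H) and the equation for $U$, the functions $U'$, $U^2-r_0^2$, $w$ and $W-F''(r_0^2)$ are Schwartz, and $U''=wU$. Set
$$L_-=-\partial_x^2+w,\qquad L_+=L_-+2U\mathcal BU .$$

The operator $L_+$ is a Sturm–Liouville operator with leading coefficient $\nu(U^2)>0$. Its potential tends to $2r_0^2F''(r_0^2)>0$. Since $L_+U'=0$ and $U'>0$, we have $L_+\ge0$, and $0$ is a simple isolated eigenvalue.

For $\psi$ with $d=d(\psi)$ small, write
$$\varepsilon=\varepsilon_1+i\varepsilon_2=\psi-U,\qquad\eta=|\psi|^2-U^2=2U\varepsilon_1+|\varepsilon|^2 .$$
Then $\|\psi\|_\infty\lesssim1$, and
$$|\varepsilon(x)|\le(1+|x|^{1/2})\,d,\qquad\eta'=2\operatorname{Re}(\bar\psi\varepsilon')+2U'\varepsilon_1,\qquad\|\eta\|_{H^1}\lesssim d. \tag{6.1}$$
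In particular $|\psi|^2\le r_0^2+Cd$. Theorem 1 therefore has the following consequence.

**(C)** *For small $\delta_0$, a solution with $\operatorname{dist}(\Psi(t))<\delta_0$ throughout $[0,T^*)$ has $T^*=\infty$.*

*Energy.* Taylor's formula for $\mathcal G$ and the identity $U''=wU$ give
$$E(\psi)-E(U)=\int\big(|\varepsilon'|^2+w|\varepsilon|^2\big)+\tfrac12\langle\mathcal B\eta,\eta\rangle+O(d^3). \tag{6.2}$$

*Momentum.* Let $j=\operatorname{Im}(\bar\psi\psi')$. The untwisted momentum is
$$\mathcal P(\psi)=\lim_{x_\pm\to\pm\infty}\Big(\int_{x_-}^{x_+}j-r_0^2[\arg\psi]_{x_-}^{x_+}\Big)\pmod{2\pi r_0^2}.$$
The limit exists because $(1-r_0^2/|\psi|^2)j$ is integrable near infinity. It is invariant under translations and phase rotations.

For $\xi\in H^1$ we have $\mathcal P(\psi+\xi)-\mathcal P(\psi)=\operatorname{Im}\int\bar\xi(2\psi'+\xi')$. Along solutions, therefore,
$$\frac{d\mathcal P}{dt}=2\operatorname{Im}\int\bar\Psi_t\Psi_x=\int\partial_x\big(F-|\Psi_x|^2-\tfrac12k\rho_x^2\big)=0 .$$

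For small $d$,
$$\mathcal P(\psi)=\int_{-1}^1j-r_0^2[\arg\psi]_{-1}^1+\int_{|x|>1}\Big(1-\frac{r_0^2}{|\psi|^2}\Big)j .$$
Since $\|j\|_2\lesssim d$, replacing $|\psi|^2$ by $U^2$ costs $O(d^2)$. By (6.1), then replacing $j$ by $U\varepsilon_2'-U'\varepsilon_2$ also costs $O(d^2)$. Finally, $[\arg\psi]_{-1}^1=\pi+[\varepsilon_2/U]_{-1}^1+O(d^2)$ modulo $2\pi$. When we integrate by parts the boundary terms cancel, and we obtain
$$\mathcal P(\psi)=\pi r_0^2-2\int U'\varepsilon_2+O(d^2). \tag{6.3}$$

*Modulation.* Suppose that $\operatorname{dist}(\Psi(t))<\delta_0$ on a time interval, with $\delta_0$ small. We choose $x_0(t),\varphi(t)$ so that $\psi=e^{-i\varphi}\Psi(t,\cdot+x_0)$ satisfies
$$\int U'\varepsilon_1=\int UU'\varepsilon_2=0 \tag{6.4}$$
and $d(\psi)\lesssim\operatorname{dist}(\Psi(t))$. This is possible by the implicit function theorem, because the Jacobian at $U$ is $\operatorname{diag}(\int U'^2,-\int U^2U')$.

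Any two choices of parameters that make $d$ small are close to each other, modulo $2\pi$ in $\varphi$. So the parameters are unique in this sense and can be taken $C^1$ in $t$.

We have $\nabla\mathcal G(U^2+\eta)=w+\mathcal B\eta+O_{H^{-1}}(d^2)$. Together with (6.1), this gives
$$\partial_t\varepsilon_1=L_-\varepsilon_2+\dot x_0U'+R_1,\qquad\partial_t\varepsilon_2=-L_+\varepsilon_1-\dot\varphi U+R_2, \tag{6.5}$$
where $|\langle R_l,\chi\rangle|\le C_\chi d\,(d+|\dot x_0|+|\dot\varphi|)$ for each Schwartz function $\chi$. Differentiating (6.4), we obtain
$$|\dot x_0|+|\dot\varphi|\lesssim d,\qquad\langle R_l,\chi\rangle=O(d^2). \tag{6.6}$$

### 6.2. Coercivity

On $\dot H^1=\{y\text{ real}:y'\in L^2\}$, define $q(y)=\int (y')^2+wy^2$. We write $q(\cdot,\cdot)$ for the associated bilinear form.

**Lemma 10.** *Let $\chi$ be a real Schwartz function. Suppose that $y=0$ is the only element of $\dot H^1$ with $q(y)\le0$ and $\int\chi y=\int UU'y=0$. Then there is $C$ such that (6.4) and $d\le1/C$ imply*
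$$d^2\le C\big(E(\psi)-E(U)\big)+C^2\Big(\int\chi\varepsilon_2\Big)^2 .$$

*Proof.* Suppose that $\psi_n$ violates the claim with $C=n$. Let $\hat\varepsilon_n=\varepsilon_n/d_n$ and $\hat\eta_n=\eta_n/d_n$. By (6.2), the ratios $(E(\psi_n)-E(U))/d_n^2$ are bounded. Their upper limit is at most $0$, and $\int\chi\operatorname{Im}\hat\varepsilon_n\to0$.

Along a subsequence, $\hat\varepsilon_n\to y_1+iy_2$ locally uniformly, and
$$\sigma_n=\hat\varepsilon_n'-(y_1+iy_2)'\rightharpoonup0\ \text{ in }L^2,\qquad\tau_n=\hat\eta_n-2Uy_1\rightharpoonup0\ \text{ in }H^1 .$$
In particular $y_1\in H^1$. The limits satisfy $\int U'y_1=\int UU'y_2=\int\chi y_2=0$.

By (6.1) and dominated convergence, $\tau_n'=2\operatorname{Re}(\bar\psi_n\sigma_n)+o(1)$ in $L^2$. Hence (6.2) gives
$$\frac{E(\psi_n)-E(U)}{d_n^2}=\langle L_+y_1,y_1\rangle+q(y_2)+\int g_{\psi_n}(\sigma_n,\sigma_n)+\tfrac12F''(r_0^2)\|\tau_n\|_2^2+o(1).$$
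The metrics $g_{\psi_n}$ are uniformly positive, so $q(y_2)\le0$. By hypothesis, $y_2=0$. It follows that $y_1=0$ and that $\sigma_n,\tau_n\to0$ in $L^2$. This contradicts the normalization $\|\hat\varepsilon_n'\|_2^2+\|\hat\eta_n\|_2^2+|\hat\varepsilon_n(0)|^2=1$. ∎

We next compute $q$. For $x\ne0$,
$$(y')^2+wy^2=U^2\big((y/U)'\big)^2+\big(U'y^2/U\big)' .$$
If $y\in\dot H^1$ and $y(0)=0$, then $y^2=o(|x|)$ at the origin, so the last term integrates to zero. Thus
$$y(0)=0\ \Longrightarrow\ q(y)\ge0,\ \text{ with equality exactly when }y=c_1U+c_2|U|. \tag{6.7}$$

Let $\vartheta$ be the primitive of $(r_0^2-U^2)/(2U^2)$ on $\mathbb R\setminus\{0\}$ for which $\vartheta+r_0^2/(2F(0)x)$ extends to a smooth odd function. Put $\phi=U\vartheta$. Then $\phi$ is smooth and bounded, $\phi'$ is Schwartz, and $\phi(0)\ne0$.

From $UL_-\phi=-(U^2\vartheta')'$ we get $L_-\phi=U'$. Integration by parts gives
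$$\int U'\phi=\lim_{\delta\downarrow0}\Big((r_0^2-U(\delta)^2)\vartheta(\delta)+\int_\delta^\infty(r_0^2-U^2)\vartheta'\Big)=\frac\Lambda2 .$$
Every $y\in\dot H^1$ can be written as $y=y_0+\alpha\phi$ with $y_0(0)=0$. Expanding $q(y-\alpha\phi)$, we find
$$q(y)=q(y_0)+2\alpha\int U'y-\frac\Lambda2\alpha^2. \tag{6.8}$$

### 6.3. Stability when $\Lambda<0$

Take $\chi=U'$ in Lemma 10. Suppose that $q(y)\le0$ and $\int U'y=\int UU'y=0$. Then (6.7) and (6.8) give $\alpha=0$ and $y=c_1U+c_2|U|$. The two orthogonality conditions force $c_1=c_2=0$. So the lemma applies.

Write $d(t)=d(\psi(t))$. While $\operatorname{dist}(\Psi(t))<\delta_0$, conservation of $\mathcal P$ and (6.3) give
$$\Big|\int U'\varepsilon_2(t)\Big|\lesssim d(0)+d(t)^2 .$$
Conservation of $E$, (6.2) and Lemma 10 then give $d(t)^2\lesssim d(0)^2+d(t)^4$. For small $\delta_0$, this yields $d(t)\le C\operatorname{dist}(\Psi_0)$.

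By continuity, if $\operatorname{dist}(\Psi_0)$ is small enough, the bound holds on the whole lifespan. By (C), the lifespan is infinite. Estimate (6.6) and time reversal complete the proof of (i).

### 6.4. Instability when $\Lambda>0$

*An unstable mode.* Since $\int U'|U|=r_0^2\neq0$, we can choose $c$ so that $y=\phi+c|U|$ satisfies $\int U'y=0$. By (6.8), $q(y)=-\Lambda/2<0$. Cut $y$ off at a large scale and subtract a small multiple of $U'$. This gives an element of $H^1\cap(U')^\perp$ on which $q$ is negative.

On $(U')^\perp$, put $\|y\|_*^2=\langle L_+^{-1}y,y\rangle$. The Cauchy–Schwarz inequality gives $\|y\|_2^2\lesssim\|y\|_{H^1}\|y\|_*$. So $q(y)\ge\|y\|_{H^1}^2-C\|y\|_{H^1}$ when $\|y\|_*=1$. Therefore
$$\inf\{q(y):y\in H^1\cap(U')^\perp,\ \|y\|_*=1\}=-\lambda^2$$
for some $\lambda>0$, and minimizing sequences are bounded in $H^1$.

Since $w$ decays, a weak limit $Y_2$ satisfies $q(Y_2)\le-\lambda^2$ and $\|Y_2\|_*\le1$. It is thus a minimizer. Its Euler–Lagrange equation is $L_-Y_2=-\lambda^2L_+^{-1}Y_2+c'U'$. With $Y_1=\lambda^{-1}L_-Y_2$, we obtain
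$$L_-Y_2=\lambda Y_1,\qquad L_+Y_1=-\lambda Y_2. \tag{6.9}$$

Elliptic regularity gives $Y_1,Y_2\in H^\infty$. Replacing the coefficients in (6.9) by their limits at infinity produces Schwartz errors. The symbol of the limiting system has determinant, up to sign,
$$\lambda^2+\xi^2\big(\nu(r_0^2)\xi^2+2r_0^2F''(r_0^2)\big)\ge\lambda^2 .$$
Hence $Y_1$ and $Y_2$ are Schwartz. By (6.9), $\int UY_1=\int U'Y_2=0$.

*Lemma 10 applies with $\chi=Y_1$.* Since $q(Y_2)<0$, (6.7) shows that $Y_2(0)\ne0$. Suppose that $q(y)\le0$ and $\int Y_1y=\int UU'y=0$. Then $q(y,Y_2)=0$. Write $y=y_0+\alpha Y_2$ with $y_0(0)=0$. We get
$$0\le q(y_0)=q(y)+\alpha^2q(Y_2).$$
So $\alpha=0$ and $y=c_1U+c_2|U|$. Now $q(U,Y_2)=0$, while $q(|U|,Y_2)=-2U'(0)Y_2(0)\ne0$. This gives $c_2=0$. Then $\int UU'y=0$ gives $c_1=0$.

*Escape.* Let $\Psi_0=U+i\delta Y_2$. For small $\delta>0$, (6.2) gives
$$\beta:=E(U)-E(\Psi_0)=-\delta^2q(Y_2)+O(\delta^3)>0 .$$
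Suppose that $\operatorname{dist}(\Psi(t))<\delta_0$ on $[0,T^*)$. By (C), $T^*=\infty$. Put
$$A_1=\int Y_2\,\varepsilon_1,\qquad A_2=\int Y_1\,\varepsilon_2 .$$
Both are $O(d)$. By (6.5), (6.6) and (6.9),
$$\dot A_1=\lambda A_2+O(d^2),\qquad\dot A_2=\lambda A_1+O(d^2).$$
Lemma 10 and conservation of energy give $C^2A_2^2\ge d^2+C\beta$. If $\delta_0$ is small, independently of $\delta$, it follows that
$$\frac d{dt}(A_1A_2)\ge\lambda A_2^2-C'd^3\ge\frac{\lambda\beta}{C}>0\qquad\text{for all }t\ge0 .$$
This contradicts $|A_1A_2|\lesssim\delta_0^2$, and proves (ii) with $Y=Y_2$. ∎

## References

The references are given from memory and serve for attribution only. The account of prior work reflects [LQ] and the literature known to me.

- [AH] C. Audiard, B. Haspot, *Global well-posedness of the Euler–Korteweg system for small irrotational data*, Comm. Math. Phys. (2017).
- [BDD] S. Benzoni-Gavage, R. Danchin, S. Descombes, *Well-posedness of one-dimensional Korteweg models*, Electron. J. Differential Equations (2006).
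- [BDDJ] S. Benzoni-Gavage, R. Danchin, S. Descombes, D. Jamet, *Structure of Korteweg models and stability of diffuse interfaces*, Interfaces Free Bound. (2005).
- [BHS] A. de Bouard, N. Hayashi, J.-C. Saut, *Global existence of small solutions to a relativistic nonlinear Schrödinger equation*, Comm. Math. Phys. (1997).
- [C] D. Chiron, *Stability and instability for subsonic traveling waves of the nonlinear Schrödinger equation in dimension one*, Anal. PDE (2013).
- [CJS] M. Colin, L. Jeanjean, M. Squassina, *Stability and instability results for standing waves of quasi-linear Schrödinger equations*, Nonlinearity (2010).
- [CSU] N.-H. Chang, J. Shatah, K. Uhlenbeck, *Schrödinger maps*, Comm. Pure Appl. Math. (2000).
- [GS] P. Gravejat, D. Smets, *Asymptotic stability of the black soliton for the Gross–Pitaevskii equation*, Proc. London Math. Soc. (2015).
- [IT] M. Ifrim, D. Tataru, *Global solutions for 1D cubic dispersive equations, Part III: the quasilinear Schrödinger flow*, arXiv (2023).
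- [KPV] C. Kenig, G. Ponce, L. Vega, *The Cauchy problem for quasi-linear Schrödinger equations*, Invent. Math. (2004).
- [LQ] E. Le Quiniou, *Orbital stability of black solitons for quasilinear Schrödinger equations with nonzero conditions at infinity*, arXiv (May 2026).
- [MMT] J. Marzuola, J. Metcalfe, D. Tataru, *Quasilinear Schrödinger equations III: large data and short time*, Arch. Ration. Mech. Anal. (2021).
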